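\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\dt}[1]{\det\nolimits_{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Curved Kakeya--Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
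We prove endpoint Kakeya--Brascamp--Lieb inequalities for arbitrary $C^{1,1}$ submanifolds, with the optimal power of the Brascamp--Lieb constant. Tao's endpoint curved multilinear Kakeya conjecture is a special case. For $C^{1,\alpha}$ submanifolds, and for the endpoint multilinear restriction problem, we reduce the loss to $\exp(C\sqrt{\log\log R})$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Brascamp--Lieb inequalities}
Fix integers $1\le k_j<n$ and exponents $p_j>0$, $1\le j\le m$, with $P:=\sum_jp_j\ge1$. Put $n_j:=n-k_j$. We use the truncated Brascamp--Lieb (BL) constants from \cite{ZK}.

\begin{definition}
Let $\vec T=(T_1,\dots,T_m)$ be subspaces of $\R^n$ with $\dim T_j=k_j$, and let $0<r<R$. We write $\BL(\vec T,\vec p,(r,R))$ for the best constant $A$ in
\[
\int_{B(0,R)}\prod_jf_j(x+T_j)^{p_j}\,dx\le A\prod_j\Bigl(\int_{\R^n/T_j}f_j\Bigr)^{p_j},
\]
where each $f_j\ge0$ is constant on the cubes of a tiling of side length $r$. The supremum over $r<R=1$ is denoted by $\BL_{\rm loc}(\vec T,\vec p)$, and the supremum over all $r<R$ by $\BL(\vec T,\vec p)$.
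\end{definition}

By \cite{BCCT}, $\BL(\vec T,\vec p)$ is finite exactly when
\begin{equation}\label{eq:BCCT}
\sum_jp_jk_j=(P-1)n,\qquad \sum_jp_j\dim(V\cap T_j)\le(P-1)\dim V
\end{equation}
for all subspaces $V$. It is then bounded near $\vec T$ \cite[Theorem 1.1]{BBFL}. For a general datum the truncated constant grows like a power of $R/r$ \cite{Mal}. In the Loomis--Whitney case $m=n$, $k_j=1$, $p_j=1/(n-1)$, one has $\BL(\vec T,\vec p)=|T_1\wedge\dots\wedge T_n|^{-1/(n-1)}$.

\subsection{Multilinear Kakeya inequalities}
In a Kakeya--Brascamp--Lieb (KBL) inequality the direction $T_j$ is allowed to vary within the $j$-th factor. The Loomis--Whitney case is due to Bennett, Carbery, and Tao \cite{BCT} away from the endpoint, and to Guth \cite{Guth} at the endpoint; see also \cite{CV}. Zhang \cite{Zha} treated all scale-invariant data.

Zorin-Kranich \cite[Theorem 1.3]{ZK} proved the general endpoint inequality for affine subspaces. If $\BL(\vec T,\vec p,(1,R))\le A$ for all tuples from families $\mathcal T_j$, then
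\begin{equation}\label{eq:ZK}
\int_{B(0,R)}\prod_j\bigl(\#\{T\in\mathcal T_j:\dist(x,T)\le1\}\bigr)^{p_j}dx\le C^PA\prod_j|\mathcal T_j|^{p_j}.
\end{equation}

These endpoint results rest on the polynomial method. They extend to algebraic varieties, with constants that depend on the degree \cite{BG,Zha,ZK,Dun}. Without algebraicity, iterating the affine estimate over $\log\log R$ scales loses a power of $\log R$, see \cite[Remark 1.5]{Tao} and \cite{Li}. Tao removed this loss for $C^2$ curves away from the endpoint, and conjectured that it can be removed at the endpoint \cite[Theorem 1.3 and Remark 1.6]{Tao}.

\subsection{Main result}
We work with graphs of delta-convex maps in the sense of \cite{VZ}.

\begin{definition}
A $k$-dimensional \emph{$K$-sheet} is a set $H=\{y+g(y):y\in U\}$, where
\begin{itemize}
\item $U$ is a convex open subset of a $k$-dimensional subspace $T$,
\item $g:U\to T^\perp$ is $K$-Lipschitz, and
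\item there is a $K$-Lipschitz function $\zeta:U\to\R$ such that $\zeta+\langle\xi,g\rangle$ is convex whenever $|\xi|\le1$.
\end{itemize}
We put $\deg H:=(1+K)^k$ and write $\sigma_H$ for the $k$-dimensional Hausdorff measure on $H$. For a finite family $\cH$ of sheets, with repetitions allowed, $\deg\cH:=\sum_{H\in\cH}\deg H$.
\end{definition}

The definition is invariant under dilations. Affine subspaces are $0$-sheets. A $C^{1,1}$ graph over a ball of radius $R$ with $\|Dg\|\le K$ and $\operatorname{Lip}(Dg)\le K/R$ is a $K$-sheet: if the ball is centered at $0$, take $\zeta(y)=K|y|^2/(2R)$. Graphs of Lipschitz convex functions are sheets, and so are Lipschitz curves for which $g'$ has bounded variation.

\begin{theorem}\label{thm:main}
Let $R>1$, and let $\cH_j$ be finite families of $k_j$-dimensional sheets. Assume that
\begin{equation}\label{eq:hyp}
\BL\bigl((T_{z_1}H_1,\dots,T_{z_m}H_m),\vec p,(1,\sqrt R)\bigr)\le A
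\end{equation}
whenever $z_j\in H_j\in\cH_j$ are points of differentiability in a common unit ball. Then
\begin{equation}\label{eq:main}
\int_{B(0,R)}\prod_{j}\Bigl(\sum_{H\in\cH_j}\sigma_H(B(x,1))\Bigr)^{p_j}dx\le C^PA^2\prod_{j}(\deg\cH_j)^{p_j},
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

The function $\sigma_H(B(x,1))$ plays the role of the indicator function of the unit neighborhood of $H$. Thus \eqref{eq:main} is the curved form of \eqref{eq:ZK}. For a fixed datum, $\BL(\vec T,\vec p,(1,\sqrt R))^2$ and $\BL(\vec T,\vec p,(1,R))$ grow at the same rate in $R$.

For affine subspaces the linear dependence on $A$ in \eqref{eq:ZK} is better, and we do not recover it. For curved sheets linear dependence is false. Proposition~\ref{prop:ex} shows that \emph{the power $A^2$ is optimal, and \eqref{eq:main} fails for $C^{1,\alpha}$ curves whenever $\alpha<1$.}

\subsection{A more precise KBL inequality}
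For a positive semidefinite matrix $E$, let $\dt{T}E$ be the determinant of the restriction of its quadratic form to the subspace $T$. Let $\cQ$ be the grid of unit cubes, and let $\cQ_R$ consist of those that meet $B(0,R)$. The next result needs no transversality assumption.

\begin{theorem}\label{thm:precise}
Let $R>1$, let $\cH_j$ be finite families of $k_j$-dimensional sheets, and put
\[
G(Q):=\inf_{R^{-1}I\le E\le I}(\det E)^{1-P}\prod_j\Bigl(\sum_{H\in\cH_j}\int_{3Q}\dt{T_zH}E\,d\sigma_H(z)\Bigr)^{p_j}.
\]
Then $\sum_{Q\in\cQ_R}G(Q)\le C^P\prod_j(\deg\cH_j)^{p_j}$.
\end{theorem}

The link with BL constants is the following inequality, proved in Lemma~\ref{lem:det}. For $R^{-1}I\le E\le I$,
\begin{equation}\label{eq:link}
(\det E)^{P-1}\le C^P\,\BL(\vec T,\vec p,(1,\sqrt R))^2\prod_j(\dt{T_j}E)^{p_j}.
\end{equation}
In particular, Theorem~\ref{thm:precise} contains the analogue for sheets of the Fremlin tensor norm estimate \cite[Theorem 1.7]{ZK}, with weight $\BL(\vec T,\vec p,(1,\sqrt R))^{-2/P}$.

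\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:precise}]
Let $x\in Q$, so that $B(x,1)\subset3Q$. Bound each integrand in the definition of $G(Q)$ from below by its infimum over $B(x,1)$, and use \eqref{eq:hyp} and \eqref{eq:link}. This shows that the integrand in \eqref{eq:main} is at most $C^PA^2G(Q)$. Now sum over $Q$.
\end{proof}

\subsubsection{Loomis--Whitney case}
If $\sum_jk_j=n$, then Fischer's inequality gives $|T_1\wedge\dots\wedge T_m|^2\det E\le\prod_j\dt{T_j}E$. Taking $p_j=1/(m-1)$ and $R\to\infty$, we obtain the following.

\begin{corollary}\label{cor:LW}
If $\sum_jk_j=n$, then
\[
\sum_{Q\in\cQ}\Bigl(\sum_{H_j\in\cH_j}\int_{Q^m}\Bigl|\bigwedge_jT_{z_j}H_j\Bigr|^2\prod_jd\sigma_{H_j}(z_j)\Bigr)^{\frac1{m-1}}\le C\prod_j(\deg\cH_j)^{\frac1{m-1}}.
\]
\end{corollary}

\subsection{KBL inequality for submersions}
Let $\B$ be the unit ball, and write $J\pi:=\det(D\pi D\pi^*)^{1/2}$.

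\begin{theorem}\label{thm:sub}
Let $V\subset\B$ be open, and let $(\Omega_j,\mu_j)$ be $\sigma$-finite measure spaces. Let $\pi_{j,\omega}:V\to\R^{n_j}$ be $C^1$ submersions depending measurably on $\omega\in\Omega_j$. Assume that every fiber of $\pi_{j,\omega}$ is covered by $k_j$-dimensional sheets of total degree at most $D_j$, and that
\[
\BL_{\rm loc}\bigl((\ker D\pi_{j,\omega_j}(x))_j,\vec p\bigr)\le A\qquad\text{for all }x\in V,\ \omega_j\in\Omega_j.
\]
Then for all jointly measurable $f_{j,\omega}\ge0$,
\[
\int_V\prod_j\Bigl(\int_{\Omega_j}(f_{j,\omega}\circ\pi_{j,\omega})\,J\pi_{j,\omega}\,d\mu_j\Bigr)^{p_j}\le C^PA^2\prod_j\Bigl(D_j\int_{\Omega_j}\|f_{j,\omega}\|_1\,d\mu_j\Bigr)^{p_j}.
\]
\end{theorem}

When each $\Omega_j$ is a point, this is a nonlinear BL inequality, for which sharp local constants are known \cite{BBBCF}. The general case gives Tao's conjecture.

\begin{corollary}\label{cor:Tao}
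Let $A\ge2$ and let $V\subset B(0,A)$ be open. For $1\le j\le n$ let $\pi_{j,\omega}:V\to\R^{n-1}$ be measurable families of $C^2$ maps whose first two derivatives are bounded by $A$. Assume that at each point the singular values of $D\pi_{j,\omega}$ are at least $1/A$, and that $|\bigwedge_j\ker D\pi_{j,\omega_j}|\ge1/A$. Let $V':=\{x:B(x,1/A)\subset V\}$. Then for $\frac1{n-1}\le p\le\infty$ and $t>0$,
\[
\Bigl\|\prod_{j=1}^n\mu_j\{\omega:|\pi_{j,\omega}|\le t\}\Bigr\|_{L^p(V')}\le A^Ct^{n/p}\prod_{j=1}^n\mu_j(\Omega_j).
\]
\end{corollary}

\begin{proof}[Proof assuming Theorem~\ref{thm:sub}]
The case $p=\infty$ is trivial, so by interpolation we may take $p=1/(n-1)$. Let $V''$ be the set of points at distance more than $1/(2A)$ from $V^c$. Fix $\pi=\pi_{j,\omega}$ and $x_0\in V''$, and put $T=\ker D\pi(x_0)$ and $\rho=cA^{-2}$ with $c$ small.

On the product of the $\rho$-balls in $T$ and $T^\perp$ centered at $x_0$, the derivative $D\pi$ varies by $O(c/A)$. By the implicit function theorem, the fiber through $x_0$ meets this product in a graph with $\|Dg\|\le1$ and $\|D^2g\|\le CA^2$. This graph is a $1$-sheet. Hence every fiber in $V''$ is covered by $A^C$ such sheets. After a dilation, apply Theorem~\ref{thm:sub} on $V''$ with $f_{j,\omega}=\mathbf 1_{\{|\cdot|\le t\}}$.
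\end{proof}

\subsection{Lower regularity and Fourier extension}
The examples that exclude $C^{1,\alpha}$ regularity in Theorem~\ref{thm:main} have degenerating transversality. Near a fixed datum one may still hope for an estimate without loss. We do not prove this, but we obtain a loss smaller than every power of $\log R$.

\begin{theorem}\label{thm:holder}
Let $\BL(\vec T^0,\vec p)<\infty$ and $0<\alpha\le1$. There are $\epsilon_0>0$ and $C_0$ with the following property. Let $R\ge10$, and let $\cH_j$ be finite families of graphs of maps $g:T_j^0\to(T_j^0)^\perp$ with $\|Dg\|\le\epsilon_0$ and $\|Dg(y)-Dg(y')\|\le(|y-y'|/R)^\alpha$. Then
\[
\int_{B(0,R)}\prod_j\bigl(\#\{H\in\cH_j:\dist(x,H)\le1\}\bigr)^{p_j}dx\le e^{C_0\sqrt{\log\log R}}\prod_j|\cH_j|^{p_j}.
\]
\end{theorem}

The same argument applies to wave packets.

\begin{theorem}\label{thm:fourier}
Let $\BL(\vec T^0,\vec p)<\infty$, and let $\Sigma_j\subset\R^n$ be a smooth submanifold whose normal space at a point $\xi_j$ is $T_j^0$. There is $C_0$ such that, for all $R\ge10$ and all $f_j$ supported in sufficiently small fixed neighborhoods of $\xi_j$,
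\[
\int_{B(0,R)}\prod_j|\widehat{f_j\,d\sigma_{\Sigma_j}}|^{2p_j}\le e^{C_0\sqrt{\log\log R}}\prod_j\|f_j\|_{L^2(\Sigma_j)}^{2p_j}.
\]
\end{theorem}

This estimate was known with loss $R^\epsilon$ \cite{BCT,BBFL}, and with loss $(\log R)^C$ in the Loomis--Whitney case \cite[\S4.3]{Ben}, \cite{Tao}. The endpoint multilinear restriction conjecture asserts that there is no loss, and it remains open.

\subsection{Method and notation}
We keep the duality scheme of \cite{Guth,CV,ZK}, but replace the polynomial by a convex function obtained from optimal transport (Section~\ref{sec:convex}). B\'ezout's theorem is replaced by a bound for the gradient image of a convex function on a sheet (Section~\ref{sec:proof}). Section~\ref{sec:ex} contains the examples, and Section~\ref{sec:entropy} proves Theorems~\ref{thm:holder} and~\ref{thm:fourier}.

Barthe \cite{Bar} used the Brenier map to prove BL inequalities. The closest precedent for our argument is Serre's transport proof of a determinant inequality for positive tensors with controlled divergence \cite{Ser}. Indeed, the case of curves in Corollary~\ref{cor:LW} can also be derived from his inequality, applied to a mollification of $\sum_H\tau_H\otimes\tau_H\,\sigma_H$, where $\tau_H$ is the unit tangent. We have not seen this consequence recorded. Related planar inequalities appear in \cite{GRS,DP}, and a related use of Monge--Amp\`ere potentials for local smoothing is described in \cite{Wang}.

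Section~\ref{sec:entropy} uses the entropy formulation of BL inequalities \cite{CC} and transport to a Gaussian, as in \cite{Rio}. The use of nearly extremal Gaussians at each scale comes from \cite{BBBCF}.

We write $X\lesssim Y$ for $X\le CY$. In Sections~\ref{sec:convex}--\ref{sec:ex} constants depend only on $n$.

\section{Convex functions with large Hessian}\label{sec:convex}

The following statement takes the place of Guth's visibility lemma.

\begin{proposition}\label{prop:convex}
Let $R>1$, and let $M:\cQ_R\to[0,\infty)$ satisfy $\sum_QM(Q)=1$. There are a smooth $1$-Lipschitz convex function $\phi$ on $\R^n$ and symmetric matrices $E_Q$ such that, for all $Q\in\cQ_R$ and $x\in3Q$,
\[
R^{-1}I\le E_Q\le I,\qquad\det E_Q\gtrsim M(Q),\qquad E_Q\lesssim\nabla^2\phi(x).
\]
\end{proposition}

By Alexandrov's theorem, a convex function $\psi$ has a second order Taylor expansion almost everywhere. The resulting pointwise Hessian $\nabla^2\psi$ is the density of the absolutely continuous part of the distributional Hessian, which is a positive semidefinite measure. Hence
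\begin{equation}\label{eq:mollify}
\nabla^2(\psi*\eta)\ge(\nabla^2\psi)*\eta\qquad\text{for }0\le\eta\in C_c^\infty.
\end{equation}

\begin{theorem}[Brenier, McCann; see {\cite[Theorems 2.12 and 4.8]{Vil}}]\label{thm:brenier}
Let $M$ be a compactly supported probability density on $\R^n$. There is a $1$-Lipschitz convex function $\psi:\R^n\to\R$ with $\det\nabla^2\psi\ge|\B|M$ almost everywhere.
\end{theorem}

Here $\nabla\psi$ transports $M$ to the uniform measure on $\B$, and $\psi$ is taken to be a supremum of affine functions with slopes in $\B$.

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Apply Theorem~\ref{thm:brenier} to the density $\sum_QM(Q)\mathbf 1_Q$, and put $h_Q:=\int_Q\nabla^2\psi$. Since $\det^{1/n}$ is concave on positive semidefinite matrices, $\det h_Q\ge|\B|M(Q)$.

Fix a probability density $\eta\in C_c^\infty$ that is positive on $[-2,2]^n$. By \eqref{eq:mollify} and the Lipschitz bound,
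\[
h_Q\lesssim\nabla^2(\psi*\eta)(x)\lesssim I\qquad\text{for }x\in3Q.
\]
Choose $c>0$ such that $ch_Q\le I$. Let $E_Q$ arise from $ch_Q$ by replacing each eigenvalue $\lambda$ with $\max(\lambda,1/R)$. Finally put
\[
\phi(x):=\tfrac12\bigl(\psi*\eta(x)+\sqrt{R^2+|x|^2}\bigr).
\]
The Hessian of the square root is $\gtrsim R^{-1}I$ on each $3Q$. Therefore $E_Q\le ch_Q+R^{-1}I\lesssim\nabla^2\phi$ on $3Q$.
\end{proof}

\section{Proof of Theorems~\ref{thm:precise} and~\ref{thm:sub}}\label{sec:proof}

\subsection{Degree estimate}

\begin{lemma}\label{lem:degree}
Let $\phi\in C^2(\R^n)$ be convex and $1$-Lipschitz. Every sheet $H$ satisfies
\[
\int\dt{T_zH}\nabla^2\phi(z)\,d\sigma_H(z)\lesssim\deg H.
\]
\end{lemma}

\begin{proof}
Let $\gamma(y):=y+g(y)$ and $u:=\phi\circ\gamma+\zeta$. The function $\phi$ is a supremum of affine functions with slopes $|\xi|\le1$, and each $\langle\xi,\gamma\rangle+\zeta$ is convex. Hence $u$ is convex on $U$. It is also $(1+2K)$-Lipschitz. The density of the absolutely continuous part of its Monge--Amp\`ere measure is $\det\nabla^2u$, so
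\begin{equation}\label{eq:image}
\int_U\det\nabla^2u\le|\partial u(U)|\lesssim(1+K)^k.
\end{equation}

The components of $g$ are differences of convex functions. Thus $g$ and $\zeta$ have second order expansions at almost every $y$. At such a point, with $\xi=\nabla\phi(\gamma(y))$,
\[
\nabla^2u=D\gamma^*\,\nabla^2\phi\,D\gamma+\bigl(\nabla^2\zeta+\langle\xi,\nabla^2g\rangle\bigr)\ge D\gamma^*\,\nabla^2\phi\,D\gamma.
\]
The determinant of the right-hand side is $J^2\dt{T_{\gamma(y)}H}\nabla^2\phi$, where $J:=\det(D\gamma^*D\gamma)^{1/2}\ge1$. Since $\sigma_H$ is the image of $J\,dy$, the claim follows from \eqref{eq:image}.
\end{proof}

\subsection{Determinant estimate}

\begin{lemma}\label{lem:det}
If $0<r<R$ and $R^{-2}I\le E\le r^{-2}I$, then
\[
(\det E)^{P-1}\le C^P\,\BL(\vec T,\vec p,(r,R))^2\prod_j(\dt{T_j}E)^{p_j}.
\]
\end{lemma}

\begin{proof}
The ellipsoid $\mathcal E:=\{\langle Ex,x\rangle<1\}$ lies between $B(0,r)$ and $B(0,R)$, and $|\mathcal E|\sim(\det E)^{-1/2}$. Its image $\mathcal E_j$ in $\R^n/T_j$ has volume $\sim(\dt{T_j}E/\det E)^{1/2}$.

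Let $f_j$ be the indicator function of the union of the grid cubes of side $r$ that meet $\mathcal E_j$. This union lies in $(1+\sqrt n)\mathcal E_j$. Testing the BL inequality with these functions gives
\[
|\mathcal E|\le\BL(\vec T,\vec p,(r,R))\prod_j(C|\mathcal E_j|)^{p_j}.
\]
Squaring this gives the claim.
\end{proof}

\subsection{Multilinear duality}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
The sum $\mathcal G:=\sum_{Q\in\cQ_R}G(Q)$ is finite, and we may assume that it is positive. Apply Proposition~\ref{prop:convex} with $M:=G/\mathcal G$, and put
\[
S_j(Q):=\sum_{H\in\cH_j}\int_{3Q}\dt{T_zH}E_Q\,d\sigma_H(z).
\]
The cubes $3Q$ have bounded overlap, and $E_Q\lesssim\nabla^2\phi$ on $3Q$. So Lemma~\ref{lem:degree} gives $\sum_QS_j(Q)\lesssim\deg\cH_j$. Taking $E=E_Q$ in the definition of $G(Q)$ gives
\[
\mathcal G\,M(Q)^P=G(Q)M(Q)^{P-1}\le C^P\prod_jS_j(Q)^{p_j}.
\]
Take $P$-th roots, sum over $Q$, and apply H\"older's inequality. The result is $\mathcal G^{1/P}\lesssim\prod_j(\deg\cH_j)^{p_j/P}$.
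\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $G\ge0$ be a bounded function on $V$ that is dominated by the integrand on the left-hand side. It suffices to bound $\mathcal G:=\int G$, which we may assume positive. Apply Theorem~\ref{thm:brenier} to $M:=G/\mathcal G$, and put
\[
\phi_\epsilon:=\psi*\eta_\epsilon+3\sqrt{1+|x|^2},
\]
where $\eta_\epsilon$ is a standard mollifier. Then $\phi_\epsilon$ is $4$-Lipschitz, and $\nabla^2\phi_\epsilon\ge I$ on $\B$. By \eqref{eq:mollify} and concavity, $\det\nabla^2\phi_\epsilon\gtrsim(M^{1/n}*\eta_\epsilon)^n$. Define
\[
S_j:=\int_{\Omega_j}(f_{j,\omega}\circ\pi_{j,\omega})\,J\pi_{j,\omega}\,\dt{\ker D\pi_{j,\omega}}\nabla^2\phi_\epsilon\,d\mu_j.
\]
On the intersection of a fiber with a sheet, the two tangent spaces agree almost everywhere. The coarea formula and Lemma~\ref{lem:degree} therefore give $\int_VS_j\lesssim D_j\int\|f_{j,\omega}\|_1\,d\mu_j$.

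Apply Lemma~\ref{lem:det} at each point with $R=1$ and small $r$, and take the infimum over each $\omega_j$. This gives
\[
G\,(\det\nabla^2\phi_\epsilon)^{P-1}\le C^PA^2\prod_jS_j^{p_j}.
\]
By H\"older's inequality, and Fatou's lemma as $\epsilon\to0$,
\[
\mathcal G^{1/P}=\int G^{1/P}M^{1-1/P}\lesssim A^{2/P}\prod_j\Bigl(D_j\int\|f_{j,\omega}\|_1\,d\mu_j\Bigr)^{p_j/P}.\qedhere
\]
\end{proof}

\section{Sharpness}\label{sec:ex}

\begin{proposition}\label{prop:ex}
Let $m=n$, $k_j=1$, $p_j=1/(n-1)$, and $0<\alpha\le1$. For every large $A$ there are $R$ and families $\cH_j$ of graphs with
\[
|g'|\le1,\qquad|g'(t)-g'(s)|\le2(|t-s|/R)^\alpha,
\]
such that \eqref{eq:hyp} holds and the left-hand side of \eqref{eq:main} is $\gtrsim A^{1+1/\alpha}\prod_j|\cH_j|^{p_j}$. For $\alpha=1$ these graphs are $2$-sheets.
\end{proposition}

\begin{proof}
Let $\theta>0$ be small, let $\ell:=\theta^{1/\alpha}R$, and take $R$ so large that $\theta\ell\ge10$. The function $g(t):=\theta\ell\sin(t/\ell)$, $|t|<R$, satisfies the stated bounds. Let $\cH_1$ consist of the line $\R e_1$, and let $\cH_2$ consist of the curve $\{te_1+g(t)e_2\}$.

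Let $\mathcal N$ be the set of integers $|t|\le R/2$ with $|g(t)|\le1/4$. There are $\sim R/\ell$ zeros of $g$ in this range, each contributing $\sim1/\theta$ integers. So $|\mathcal N|\sim\theta^{-1-1/\alpha}$. For $j\ge3$ let $\cH_j:=\{te_1+\R e_j:t\in\mathcal N\}$.

Where $|g|\le2$ we have $|g'|\ge\theta/2$. Hence \eqref{eq:hyp} holds with $A=C\theta^{-1/(n-1)}$. The integrand in \eqref{eq:main} is $\gtrsim1$ on each ball $B(te_1,1/4)$ with $t\in\mathcal N$, whereas $\prod_j|\cH_j|^{p_j}=|\mathcal N|^{(n-2)/(n-1)}$. The ratio is $\gtrsim|\mathcal N|^{1/(n-1)}\sim A^{1+1/\alpha}$.
\end{proof}

For $\alpha=1$ one can replace $\sin$ by $\arcsin\circ\sin$. The curve is then a polygonal $C$-sheet with slopes $\pm\theta$. So $A^2$ remains optimal for sheets even if \eqref{eq:hyp} is assumed for all tuples of tangent spaces, as in \eqref{eq:ZK}.

\section{Proof of Theorems~\ref{thm:holder} and~\ref{thm:fourier}}\label{sec:entropy}

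We split the range of scales into $N\lesssim\log\log R$ blocks, in each of which the geometry is essentially affine. The logarithm of the loss in block $i$ will be $O(\Delta_i+\sqrt{\Delta_i})$, up to summable errors, and a telescoping argument will give $\sum_i\Delta_i\lesssim1$.

Constants may now depend on $\vec T^0$, $\vec p$, $\alpha$, and the $\Sigma_j$. Let $\cK_j$ be the set of graphs of linear maps $T_j^0\to(T_j^0)^\perp$ of norm at most $\epsilon_0$. Choose $\epsilon_0$ so that $\BL(\cdot,\vec p)$ is bounded on the compact set $\cK:=\prod_j\cK_j$.

We write $\bH$, $\bh$, and $\bI$ for entropy, differential entropy, and mutual information. We use Gibbs' inequality in the form $\bh(Y)\le-\EE\log q(Y)$ for $q\ge0$ with $\int q\le1$.

\subsection{Nearly extremal Gaussians}
For $E>0$, let $\Pi_j$ be the orthogonal projection onto $E^{1/2}T_j$, and put
\begin{align*}
\Phi_{\vec T}(E)&:=\sum_jp_j\log\dt{T_j}E-(P-1)\log\det E,\\
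\Theta_{\vec T}(E)&:=\sum_jp_j\Pi_j-(P-1)I.
\end{align*}
By \eqref{eq:BCCT}, $\Phi_{\vec T}$ is invariant under scalar multiplication. Moreover,
\begin{equation}\label{eq:cocycle}
\Phi_{\vec T}(E^{1/2}E'E^{1/2})=\Phi_{\vec T}(E)+\Phi_{E^{1/2}\vec T}(E').
\end{equation}
Taylor expansion of the last term shows that, uniformly in $E$, $\vec T$, and symmetric $S$ with $\|S\|\le1$,
\begin{equation}\label{eq:taylor}
\Phi_{\vec T}(E^{1/2}e^SE^{1/2})=\Phi_{\vec T}(E)+\tr(\Theta_{\vec T}(E)S)+O(\|S\|^2).
\end{equation}
For a probability measure $\nu$ on $\cK$, let $\Phi_\nu$ and $\Theta_\nu$ be the averages over $\vec T\sim\nu$, and let $\Phi^*(\nu):=\inf_E\Phi_\nu(E)$.

\begin{lemma}\label{lem:gauss}
Let $0<\beta\le1$.
\begin{enumerate}
\item $-C\le\Phi^*(\nu)\le0$.
\item $\|\Theta_\nu(E)\|^2\lesssim\Phi_\nu(E)-\Phi^*(\nu)$ for every $E>0$.
\item Some $E$ with $I\le E\le\beta^{-1}I$ satisfies $\Phi_\nu(E)\le\Phi^*(\nu)+C\beta^{1/n}$.
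\item If random tuples $\vec T,\vec T'\in\cK$ have laws $\nu,\nu'$, then
\[
\Phi^*(\nu')\le\Phi^*(\nu)+C\beta^{1/n}+C\beta^{-1}\EE\dist(\vec T,\vec T').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:det} and $\Phi_\nu(I)=0$. For (2), average \eqref{eq:taylor} with $S=-c\Theta_\nu(E)$ and $c$ small.

For (3), we claim that there is $c>0$ with the following property. For every subspace $V$ and every $\vec T\in\cK$, there are subspaces $U_j\subset T_j$ such that
\[
\dist(w,V)\ge c|w|\ \text{ for }w\in U_j,\qquad\sum_jp_j\dim U_j\ge(P-1)\dim V^\perp.
\]
For fixed $(V,\vec T)$, take a complement $U_j$ of $T_j\cap V$ in $T_j$ and use \eqref{eq:BCCT}. The property persists nearby with a smaller $c$, so compactness proves the claim.

Start with $E$ such that $\Phi_\nu(E)\le\Phi^*(\nu)+\beta^{1/n}$. Suppose that two consecutive eigenvalues $\lambda<\lambda'$ have ratio $e^s>\beta^{-1/n}$. Let $V$ be the span of the eigenvectors with eigenvalue at most $\lambda$, and let $\Pi$ be the orthogonal projection onto $V^\perp$. Put $E_t:=Ee^{-t\Pi}$, and let $t$ increase from $0$ until $e^{s-t}=\beta^{-1/n}$.

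Every unit vector $w\in E_t^{1/2}U_j$ satisfies $|\Pi w|^2\ge1-c^{-2}e^{t-s}$. Thus the projection onto $E_t^{1/2}T_j$ satisfies $\tr(\Pi_j\Pi)\ge\dim U_j-Ce^{t-s}$. By \eqref{eq:taylor},
\[
\frac{d}{dt}\Phi_{\vec T}(E_t)=-\tr(\Theta_{\vec T}(E_t)\Pi)\le Ce^{t-s}.
\]
So this ratio is reduced to $\beta^{-1/n}$ at cost $C\beta^{1/n}$, and the other consecutive ratios are unchanged. Treating each ratio in turn and normalizing gives (3).

Part (4) follows from (3), since $\vec T\mapsto\Phi_{\vec T}(E)$ is $C\beta^{-1}$-Lipschitz when $I\le E\le\beta^{-1}I$.
\end{proof}

\subsection{A single block}

\begin{lemma}\label{lem:block}
Let $X\in\R^n$ be a random point with finitely many values, and let $\ell_j$ be further random variables. Let $L_j$ be an affine subspace determined by $\ell_j$, with direction $T_j\in\cK_j$. Fix $E>0$, and put $Y:=X+E^{-1/2}Z$, where $Z$ is an independent standard Gaussian. Let $\nu_Y$ be the law of $\vec T$ given $Y$, and put $\Delta:=\EE[\Phi_{\nu_Y}(E)-\Phi^*(\nu_Y)]$. Then
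\[
\bI(X;Y)\le\sum_jp_j\bI(\ell_j;Y)+\Delta+C\sqrt\Delta+\frac{\|E\|}2\sum_jp_j\,\EE\dist(X,L_j)^2.
\]
\end{lemma}

\begin{proof}
Put $\tilde Y:=E^{1/2}Y$ and $\tilde T_j:=E^{1/2}T_j$. Let $\nabla\psi$ be the Brenier map from the law of $\tilde Y$ to the standard Gaussian. Both densities are smooth and positive on $\R^n$, so $\nabla\psi$ is a smooth diffeomorphism \cite{CF}. The density of $\tilde Y$ has the form $e^{-v}$ with $\nabla^2v\le I$. By Caffarelli's contraction theorem \cite{Caf}, this implies $\nabla^2\psi\le I$.

Write $W:=\nabla\psi(\tilde Y)$ and $h:=\nabla^2\psi(\tilde Y)$. The change of variables formula gives
\begin{equation}\label{eq:full}
\bh(\tilde Y)-\bh(Z)=-\EE\log\det h.
\end{equation}
Since $\det h\le\dt{\tilde T_j}h\le1$, all logarithms below are integrable.

Condition on $\ell_j$, and split $\tilde Y$ into $\Pi_j^\perp\tilde Y$ and $\Pi_j\tilde Y$. Gibbs' inequality, with the standard Gaussian density centered at the point $\Pi_j^\perp E^{1/2}L_j$, gives
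\[
\bh(\Pi_j^\perp\tilde Y\mid\ell_j)\le\frac{n_j}2\log(2\pi e)+\varepsilon_j,\qquad\varepsilon_j:=\frac{\|E\|}2\EE\dist(X,L_j)^2.
\]
On each translate of $\tilde T_j$, the map $\Pi_j\nabla\psi$ is the gradient of a strictly convex function. It is therefore injective, with Jacobian $\dt{\tilde T_j}\nabla^2\psi$. Pulling back the standard Gaussian density and using Gibbs' inequality again,
\[
\bh(\Pi_j\tilde Y\mid\Pi_j^\perp\tilde Y,\ell_j)\le\frac{k_j}2\log(2\pi)+\frac12\EE|\Pi_jW|^2-\EE\log\dt{\tilde T_j}h.
\]
Adding the last two estimates gives
\begin{equation}\label{eq:cond}
\bh(\tilde Y\mid\ell_j)-\bh(Z)\le\tfrac12(\EE|\Pi_jW|^2-k_j)-\EE\log\dt{\tilde T_j}h+\varepsilon_j.
\end{equation}
We have $\sum_jp_jk_j=(P-1)n=(P-1)\EE|W|^2$. So \eqref{eq:full} and \eqref{eq:cond} imply
\begin{align*}
\bI(X;Y)-\sum_jp_j\bI(\ell_j;Y)
&=\sum_jp_j\bigl(\bh(\tilde Y\mid\ell_j)-\bh(Z)\bigr)-(P-1)\bigl(\bh(\tilde Y)-\bh(Z)\bigr)\\
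&\le\tfrac12\EE\langle\Theta_{\vec T}(E)W,W\rangle-\EE\Phi_{E^{1/2}\vec T}(h)+\sum_jp_j\varepsilon_j.
\end{align*}
Both $W$ and $h$ are functions of $Y$. By Cauchy--Schwarz and Lemma~\ref{lem:gauss}(2), the first term is at most $C(\EE\|\Theta_{\nu_Y}(E)\|^2)^{1/2}\lesssim\sqrt\Delta$. By \eqref{eq:cocycle}, the second term equals $\EE[\Phi_{\nu_Y}(E)-\Phi_{\nu_Y}(E^{1/2}hE^{1/2})]$, which is at most $\Delta$.
\end{proof}

\subsection{Iteration}\label{sec:iteration}
Suppose that we are given the following data:
\begin{itemize}
\item scales $r_0\ge\dots\ge r_N>0$ with $N\ge1$ and $r_N\lesssim1$;
\item numbers $0<\beta_i\le1$ with $\sum_{i<N}\beta_i^{1/n}\lesssim1$;
\item a random point $X\in\Z^n$ with $|X|\lesssim r_0$, and random variables $\ell_{j,i}$;
\item a measurable rule that assigns to $\ell_{j,i}$ and a point $Y_i$ an affine subspace $L_{j,i}$, with direction $T_{j,i}\in\cK_j$.
\end{itemize}
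We define the points $Y_i$ recursively, starting with $Y_0:=0$. Let $\cF_i:=\sigma(Y_0,\dots,Y_i)$, and let $\nu_i$ be the law of $\vec T_i:=(T_{j,i})_j$ given $\cF_i$. Choose $E_i$ as in Lemma~\ref{lem:gauss}(3), with $\nu=\nu_i$ and $\beta=\beta_i$. The choice is made from a countable dense set, so that it is $\cF_i$-measurable. Put
\[
Y_{i+1}:=X+r_{i+1}E_i^{-1/2}Z_{i+1},
\]
where the $Z_i$ are standard Gaussians, independent of each other and of the data. Note that $\EE|X-Y_i|^4\lesssim r_i^4$.

\begin{proposition}\label{prop:iter}
Suppose that, for all $j$ and all $i<N$,
\begin{equation}\label{eq:flat}
\EE\dist(X,L_{j,i})^2\lesssim\beta_i^2r_{i+1}^2,\qquad\EE\dist(T_{j,i},T_{j,i+1})\lesssim\beta_i^2.
\end{equation}
Then
\[
\bH(X)\le\sum_jp_j\sum_{i<N}\bI(\ell_{j,i};Y_{i+1}\mid\cF_i)+C\sqrt N.
\]
\end{proposition}

\begin{proof}
Let $\nu_i'$ be the law of $\vec T_i$ given $\cF_{i+1}$, and put $\Delta_i:=\EE[\Phi_{\nu_i'}(E_i)-\Phi^*(\nu_i')]\ge0$. We have $\EE\Phi_{\nu_i'}(E_i)=\EE\Phi_{\nu_i}(E_i)$. The choice of $E_i$ and Lemma~\ref{lem:gauss}(4), applied conditionally on $\cF_{i+1}$, therefore give
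\[
\Delta_i\le\EE\Phi^*(\nu_i)-\EE\Phi^*(\nu_{i+1})+C\beta_i^{1/n}.
\]
By Lemma~\ref{lem:gauss}(1), $\sum_i\Delta_i\lesssim1$. Hence $\sum_i\sqrt{\Delta_i}\lesssim\sqrt N$.

Apply Lemma~\ref{lem:block} conditionally on $\cF_i$, with $E=r_{i+1}^{-2}E_i$. By Jensen's inequality and \eqref{eq:flat},
\[
\bI(X;Y_{i+1}\mid\cF_i)\le\sum_jp_j\bI(\ell_{j,i};Y_{i+1}\mid\cF_i)+\Delta_i+C\sqrt{\Delta_i}+C\beta_i.
\]
The left-hand sides sum to $\bH(X)-\bH(X\mid\cF_N)$. Finally $\bH(X\mid\cF_N)\lesssim1$, because $X\in\Z^n$ and $\EE|X-Y_N|^2\lesssim1$.
\end{proof}

Both theorems will be reduced to bounding a sum $\mathcal Z:=\sum_x\prod_jF_j(x)^{p_j}$ over $x\in\Z^n\cap B(0,CR)$, which we may assume positive. We then let $X$ take the value $x$ with probability $\mathcal Z^{-1}\prod_jF_j(x)^{p_j}$, so that
\begin{equation}\label{eq:Z}
\log\mathcal Z=\bH(X)+\sum_jp_j\,\EE\log F_j(X).
\end{equation}

\subsection{H\"older continuous tangent spaces}

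\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Let $F_j(x)$ be the number of $H\in\cH_j$ within distance $1+\sqrt n$ of $x$. It suffices to bound $\mathcal Z$. Given $X$, choose $H_j$ uniformly among the $F_j(X)$ graphs counted there. Put $\ell_{j,i}:=H_j$. Let $L_{j,i}$ be the affine tangent space of $H_j$ at the point that has the same projection to $T_j^0$ as $Y_i$.

Let $a:=\alpha/2$ and $\rho_i:=R^{-(1+a)^{i-N}}$, where $N\lesssim\log\log R$ is minimal with $\rho_0\ge1/2$. Put $r_i:=R\rho_i$, so that $r_N=1$. Put $\beta_i:=\rho_i^a$ for $i\le N-2$, and $\beta_{N-1}:=1$. Then $\sum_i\beta_i^{1/n}\lesssim1$. By Taylor's theorem,
\begin{align*}
\dist(X,L_{j,i})&\lesssim1+R^{-\alpha}|X-Y_i|^{1+\alpha},\\
\dist(T_{j,i},T_{j,i+1})&\lesssim(|Y_i-Y_{i+1}|/R)^\alpha.
\end{align*}
The quantities $1$ and $R\rho_i^{1+\alpha}$ are at most $\beta_ir_{i+1}$, and $\rho_i^\alpha\le\beta_i^2$. So \eqref{eq:flat} holds. By the chain rule and data processing,
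\[
\sum_{i<N}\bI(H_j;Y_{i+1}\mid\cF_i)\le\bI(H_j;X)\le\log|\cH_j|-\EE\log F_j(X).
\]
Proposition~\ref{prop:iter} and \eqref{eq:Z} now give $\log\mathcal Z\le\sum_jp_j\log|\cH_j|+C\sqrt N$.
\end{proof}

\subsection{Wave packets}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
We fix $j$ and drop it from the notation where possible. Write $x=(y,t)\in(T_j^0)^\perp\times T_j^0$. Up to harmless changes of $f$ and unimodular factors, the extension is
\[
u(y,t)=\int e^{i(y\cdot\xi+t\cdot\varphi(\xi))}f(\xi)\,d\xi.
\]
Here $f\ne0$ is supported in the unit ball, and $\varphi\in C_c^\infty$ satisfies $\|D\varphi\|\le\epsilon_0$. Put $v(\theta):=-D\varphi(\theta)^*$.

Let $r_i:=R^{(9/10)^i}$, and let $N\lesssim\log\log R$ be minimal with $r_N\le2$. Put
\[
a_i:=r_i^{3/4},\qquad b_i:=r_i^{-2/3},\qquad\beta_i:=r_i^{-3/20}.
\]

\emph{Local energies.} Fix a smooth $\chi$ supported in the unit ball with $\|\chi\|_2=1$, and let $\chi_{i,\theta}(\xi):=b_i^{-n_j/2}\chi((\xi-\theta)/b_i)$. Put $u_N:=u$ and $\theta_N:=0$. For $i<N$ put $u_i:=\chi_{i,\theta_i}(D_y)u_{i+1}$. The function $u_i$ depends on the parameters $\theta_i,\dots,\theta_{N-1}$, and its frequencies lie in $B(\theta_i,2b_i)$.

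Let $w_i$ be the probability density proportional to $(1+|y/a_i|^2)^{-n-1}$. Any convolution $w$ of $w_i$ with a nonnegative function satisfies
\begin{equation}\label{eq:slow}
w(y)\le(1+|y-y'|/a_i)^{2n+2}\,w(y').
\end{equation}
With all convolutions taken in $y$, define
\[
e_i:=|u_i|^2*w_i*w_{i+1}*\dots*w_N.
\]
Plancherel's theorem in $\theta_i$ gives $\int|u_i|^2d\theta_i=|u_{i+1}|^2*\kappa_i$, where $\kappa_i$ is a Schwartz probability density at scale $1/b_i\le a_i$. Hence
\begin{equation}\label{eq:refine}
\tilde e_i:=\int e_i\,d\theta_i=e_{i+1}*q_i,\qquad q_i:=\kappa_i*w_i.
\end{equation}
We also have the transport estimate
\begin{equation}\label{eq:transport}
|\nabla_t\log e_i(z+v(\theta_i)t,t)|\lesssim b_i^2\qquad\text{whenever }u_i\ne0.
\end{equation}
Indeed, after removing a unimodular factor, $\nabla_t$ acts on $u_i(z+v(\theta_i)t,t)$ as the Fourier multiplier
\[
i\bigl(\varphi(\xi)-\varphi(\theta_i)-D\varphi(\theta_i)(\xi-\theta_i)\bigr).
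\]
On the frequency support this agrees with $b_i^2$ times a bump function at scale $b_i$. Since $a_ib_i\ge1$, such a multiplier has norm $O(b_i^2)$ on $L^2(w)$ for every weight satisfying \eqref{eq:slow}. This proves \eqref{eq:transport}.

Band limitation gives $|u|^2\lesssim e_N$. By \eqref{eq:slow} and \eqref{eq:transport}, $\log e_N$ is $C$-Lipschitz. So it suffices to bound $\mathcal Z$ with $F_j:=e_N$.

\emph{Random planes.} Write $X=(y_*,t)$, and let $y_N-y_*$ be independent and uniform on a unit cube. For $i=N-1,\dots,0$ in turn, let $y_i-y_{i+1}$ be independent of all earlier choices, with density $q_i$. Then draw $\theta_i$ with density $e_i(y_i,t)/\tilde e_i(y_i,t)$. Put
\[
z_i:=y_i-v(\theta_i)t,\qquad\ell_i:=(z_i,\theta_i,\dots,\theta_{N-1}),
\]
and let $L_i:=\{(z_i+v(\theta_i)s,s):s\in T_j^0\}$. These variables have bounded conditional densities and finite second moments. Together with \eqref{eq:slow}, this makes all the entropies and expectations below finite.

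We have $\EE|y_i-y_*|^2\lesssim a_i^2=\beta_i^2r_{i+1}^2$. Almost surely, $|\theta_i-\theta_{i+1}|\lesssim b_{i+1}\le\beta_i^2$. So \eqref{eq:flat} holds for the points $Y_i$ of Section~\ref{sec:iteration}.

\emph{The information estimate.} Put $\Lambda_i:=\EE\log e_i(y_i,t)+\bh(\ell_i\mid\cF_i)$. We claim that
\begin{equation}\label{eq:step}
\Lambda_{i+1}\le\Lambda_i-\bI(\ell_i;Y_{i+1}\mid\cF_i)+Cr_{i+1}^{-1/3}.
\end{equation}
Abbreviate $\cF:=\cF_{i+1}$. By the chain rule,
\begin{equation}\label{eq:chain}
\bh(\ell_{i+1}\mid\cF)-\bh(\ell_i\mid\cF)=\bh(z_{i+1}\mid\ell_i,\cF)-\bh(z_i,\theta_i\mid\ell_{i+1},\cF).
\end{equation}
Conditioning additionally on $X$ gives
\begin{equation}\label{eq:forward}
\bh(z_i,\theta_i\mid\ell_{i+1},\cF)\ge-\EE\log\frac{q_i(y_i-y_{i+1})\,e_i(y_i,t)}{\tilde e_i(y_i,t)}.
\end{equation}
Let $s$ be the $T_j^0$-component of $Y_{i+1}$, and put $y_l^s:=z_l+v(\theta_l)s$ for $l=i,i+1$. By \eqref{eq:refine}, the fraction in the next display is a probability density in $z_{i+1}$, determined by $\ell_i$ and $\cF$. Gibbs' inequality gives
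\begin{equation}\label{eq:backward}
\bh(z_{i+1}\mid\ell_i,\cF)\le-\EE\log\frac{q_i(y_i^s-y_{i+1}^s)\,e_{i+1}(y_{i+1}^s,s)}{\tilde e_i(y_i^s,s)}.
\end{equation}
By \eqref{eq:slow} and \eqref{eq:transport}, replacing $s$ with $t$ changes the logarithm in \eqref{eq:backward} by
\[
O\bigl(|s-t|(b_{i+1}^2+b_{i+1}/a_i)\bigr).
\]
This has expectation $O(r_{i+1}^{-1/3})$. Insert \eqref{eq:forward} and \eqref{eq:backward} into \eqref{eq:chain}. The factors $q_i$ and $\tilde e_i$ cancel, and we obtain
\[
\Lambda_{i+1}\le\EE\log e_i(y_i,t)+\bh(\ell_i\mid\cF_{i+1})+Cr_{i+1}^{-1/3}.
\]
This is \eqref{eq:step}.

At the finest scale, $\Lambda_N\ge\EE\log F_j(X)-C$. At the coarsest scale, \eqref{eq:transport} allows us to replace $e_0(y_0,t)$ with $e_0(z_0,0)$, at cost $O(Rb_0^2)=O(1)$. By \eqref{eq:refine}, the integral of $e_0(z_0,0)$ over all values of $\ell_0$ is $\|u(\cdot,0)\|_2^2$. Gibbs' inequality therefore gives $\Lambda_0\le\log\|f\|_2^2+C$. Summing \eqref{eq:step}, we obtain
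\[
\sum_{i<N}\bI(\ell_{j,i};Y_{i+1}\mid\cF_i)\le\log\|f_j\|_2^2-\EE\log F_j(X)+C.
\]
Proposition~\ref{prop:iter} and \eqref{eq:Z} give $\log\mathcal Z\le\sum_jp_j\log\|f_j\|_2^2+C\sqrt N$.
\end{proof}

\end{document}
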